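\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\II}{I\!I}
\newcommand{\Haus}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\veps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\loc}{\mathrm{loc}}

\title{Classical regularity of minimizers for the multiphase Canham-Helfrich functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

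\begin{document}

\begin{abstract}
We prove that the phase interfaces of energy-minimizing heterogeneous membranes are smooth, without assuming any symmetry. The multiphase Canham-Helfrich functional with line tension is minimized among branched immersed surfaces of bounded genus, with given phase areas and enclosed volume. Outside finitely many branch points and an exceptional set of Hausdorff dimension less than one, every minimizer is a $C^1$ surface whose phases are smooth up to smooth interfaces. The interfaces meet only in threes and obey Young's law. The exceptional set is empty under an explicit condition on the moduli, which allows arbitrary bending rigidities if the Gaussian moduli are close. If moreover the energy is below an explicit threshold, the minimizers are embedded and solve the J\"ulicher-Lipowsky problem in its original strong form.
\end{abstract}

\maketitle

\section{Introduction}

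A lipid vesicle made of several components may separate into domains with different elastic properties \cite{BHW}. Building on the theory of {\sc Canham} \cite{Can} \& {\sc Helfrich} \cite{Hel}, {\sc J\"ulicher \& Lipowsky} \cite{JL} describe it as a closed surface $M=M^1\cup\dots\cup M^N$ in $\RR^3$ that minimizes
\begin{equation}\label{CH}
\sum_{i=1}^N\left(\int_{M^i}\Big(\frac{\beta^i}{2}(H-H_0^i)^2+\gamma^iK\Big)\,d\Haus^2+\sigma^i\Haus^1(\partial M^i)\right)
\end{equation}
with the areas of the {\it phases} $M^i$ and the enclosed volume prescribed. Here $H=\kappa_1+\kappa_2$ and $K=\kappa_1\kappa_2$ are the mean and the Gauss curvature. The interface between phases $i$ and $j$ carries the {\it line tension} $\sigma^i+\sigma^j$. Throughout the paper,
\begin{equation}\label{range}
-2\beta^i<\gamma^i\le0,\qquad \sigma^i>0,\qquad H_0^i\in\RR .
\end{equation}

The model presupposes smooth phases that join in a $C^1$ fashion along smooth curves. {\sc Choksi, Morandotti, \& Veneroni} \cite{CMV} found minimizers among axisymmetric membranes, where the interfaces are circles by assumption. {\sc Brazda, Lussardi, \& Stefanelli} \cite{BLS} removed the symmetry by relaxing \eqref{CH} to curvature varifolds, for $-6\beta^i<5\gamma^i<0$. Their minimizers are $C^2$-rectifiable, and the interfaces are boundary measures. The equilibrium conditions at an interface have been derived only under a-priori smoothness assumptions \cite{ES,Ei}. {\sc Eichmann} \cite{Ei} needs a $C^{1,1}$ interface and a piecewise $C^3$ surface, and points out that the regularity of minimizers and of their interfaces is open.

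We prove that minimality produces the structure which the model presupposes. We minimize \eqref{CH} among branched $W^{2,2}$ immersions of bounded genus, partitioned into sets of finite perimeter. Minimizers exist (Theorem \ref{thm:ex}), and our main result, Theorem \ref{thm:main}, describes all of them. Outside finitely many branch points and a relatively closed set $\cS$ of Hausdorff dimension less than one, the interfaces are $C^\infty$ curves and each phase is $C^\infty$ up to them, except at isolated triple junctions, where Young's law holds. This is true in the whole range \eqref{range}. To say when $\cS$ is empty, put
\[
k^i:=\frac{\beta^i}2+\frac{\gamma^i}4>0,\qquad \mu^i:=-\frac{\gamma^i}4\ge0,
\]
let $k_\pm$ and $\mu_\pm$ be the largest and smallest of these numbers, and set $a:=k_+-k_-$, $b:=\mu_+-\mu_-$, $d:=k_-+\mu_-$. We show that $\cS=\emptyset$ if
\begin{equation}\label{C}
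b\,\max\Big\{\frac{16}9a,\;a+b\Big\}<d\,(a+b+d).
\end{equation}
This is not a perturbative assumption. It holds in each of the following cases (Remark \ref{rem:C}):
\begin{itemize}
\item[(i)] $\max\gamma^i-\min\gamma^i\le\frac23\min\beta^i$, with no restriction on the ratios $\beta^i/\beta^j$;
\item[(ii)] $\gamma^i=-\theta\beta^i$ with $0\le\theta\le8/9$, and $\max\beta^i<4\min\beta^i$.
\end{itemize}
Case (i) contains the common model in which the Gauss curvature term is dropped. Spontaneous curvatures and line tensions are arbitrary. Under \eqref{C} and an explicit energy bound, minimizers are embedded and regular everywhere, so that \eqref{CH} has a minimizer without any relaxation (Corollary \ref{cor:emb}). This happens for every reduced volume, on an open set of material parameters.

The difficulty is that the moduli jump across an unknown set. In a disc of radius $r$ the line energy is of order $r$. The interface can be controlled once the bending energy is of order $r^{1+\delta}$, whereas general estimates for discontinuous coefficients give only $r^{2\alpha}$ with a small $\alpha$. We close this gap by a decay estimate for composite plates that is independent of the arrangement of the phases (Proposition \ref{prop:plate}). It is proved by a Mellin transform, and \eqref{C} comes from the angular modes $0$ and $\pm2$. Higher regularity rests on rewriting the fourth-order transmission problem as a second-order system for the slope and a stress potential (Lemma \ref{lem:trans}).

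Let us indicate the work on which we draw. For one phase, existence and regularity of spheres are due to {\sc Mondino \& Scharrer} \cite{MS}, and our first comparison argument goes back to {\sc Simon} \cite{Si}. Lower bounds for two-phase energies on varying surfaces are in \cite{OR}. The competition between a discontinuous bulk energy and perimeter is familiar from optimal design on flat domains \cite{AB,Lin,KoL,La,FJ,DF}. From there we take the combination of energy decay with almost minimality, and the use of higher integrability to bound the singular set. {\sc Arroyo-Rabasa} \cite{AR} proves partial regularity for linear plates, and {\sc Lamberti \& Lemenant} \cite{LL} prove full regularity for the scalar planar problem up to contrast four. Weighted estimates under Cordes-type conditions are the subject of \cite{Ko}. Our treatment of partitions adapts ideas from immiscible fluid clusters \cite{Mo,Le}. We know of no earlier proof of interface regularity for non-symmetric minimizers of \eqref{CH}.

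The result has limits. We make no assertion at branch points, and we do not know whether $\cS$ can be nonempty when \eqref{C} fails. Above the energy threshold, our membranes may self-intersect. Our class is parametrized and has no analogue of the quantitative no-overlap constraint in \cite{BLS}, so the theorem is not a statement about the varifold minimizers constructed there.

Section \ref{sec:pre} collects known results. In Section \ref{sec:form} we formulate the problem, prove existence, and state the main theorem. Section \ref{sec:lin} contains the linear estimates, Section \ref{sec:surf} treats the surface, and Section \ref{sec:int} the interfaces.

\section{Notation and preliminaries}\label{sec:pre}

\subsection{Notation}
Discs in $\RR^2$ are denoted by $B_r(x)$, and $B_r=B_r(0)$. For a set $E$ of finite perimeter $P(E;\cdot)$ we write $\partial^*E$ for the reduced boundary and $\tau$ for its unit tangent. Sets are identified up to null sets. The symmetric part, the skew part, and the cofactor of a $2\times2$ matrix $M$ are $M^s$, $M^a$, and $\cof M$. The rotation by $\pi/2$ is $J$, and the divergence of a matrix field is taken row by row.

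\subsection{Branched immersions}
A {\it weak immersion} is a map $f\in W^{2,2}_\loc\cap W^{1,\infty}_\loc$ from an oriented surface into $\RR^3$ whose induced metric is locally uniformly positive definite. Its normal $\mathbf n$, area measure $S_f$, and second fundamental form $\II$ are given by the usual formulas. Let $\Sigma$ be a closed, possibly disconnected Riemann surface. A {\it branched immersion} of $\Sigma$ is a conformal weak immersion of the complement of a finite set with $\int(1+|\II|^2)\,dS_f<\infty$. In a conformal chart we write $Df^TDf=e^{2\lambda}\mathrm{Id}$.

By \cite[Sections 2 and 3]{KL}, $f\in W^{2,2}(\Sigma)$, and for each $x$ there is an integer $\mathfrak m(x)\ge0$ such that $\lambda-\mathfrak m(x)\log|\cdot-x|$ is continuous near $x$. The finite set $\cB:=\{\mathfrak m>0\}$ is the {\it branch set}. The Gauss-Bonnet formula and the Li-Yau inequality read
\begin{equation}\label{GB}
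\int_\Sigma K\,dS_f=2\pi\Big(\chi(\Sigma)+\sum_x\mathfrak m(x)\Big),\qquad
16\pi\sum_{x\in f^{-1}(y)}(\mathfrak m(x)+1)\le\int_\Sigma H^2\,dS_f .
\end{equation}
Weak immersions have bi-Lipschitz isothermal coordinates \cite{Ri}. Suppose that we modify $f$ on a compact subset of $\Sigma\setminus\cB$ and keep it a weak immersion. After a bi-Lipschitz reparametrization, the result is then a branched immersion with the same genus and branching orders. All our functionals are invariant under such reparametrizations, and we use these modifications freely.

The following is the bubble tree convergence of {\sc Chen \& Li} \cite[Theorem 1 and the description following it]{CL}. The two-sided bounds on the metrics come from H\'elein's theorem \cite[Section 5.1]{KL}.

\begin{theorem}[Compactness]\label{thm:CL}
Let $f_h$ be branched immersions of connected surfaces $\Sigma_h$ of genus $g$, with bounded area and bounded $\int H^2$. After translations, the images are uniformly bounded. Along a subsequence, either the areas tend to zero, or there are a branched immersion $f$ of a surface $\Sigma$ of total genus at most $g$, a finite set $Z\supseteq\cB$, open sets $V_h$ exhausting $\Sigma\setminus Z$, and orientation-preserving embeddings $\phi_h\colon V_h\to\Sigma_h$ with the following properties: $f_h\circ\phi_h\rightharpoonup f$ in $W^{2,2}_\loc(\Sigma\setminus Z)$, the induced metrics are locally uniformly bounded from above and below, and $S_{f_h}(\Sigma_h)\to S_f(\Sigma)$.
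\end{theorem}

\subsection{Almost minimal sets and partitions}
\begin{theorem}[Tamanini \cite{Ta}]\label{thm:Ta}
Let $\Omega\subseteq\RR^2$ be open and $0<\alpha<1$. Assume $P(E;B_\rho(y))\le P(E';B_\rho(y))+\Lambda\rho^{1+\alpha}$ whenever $E\triangle E'\Subset B_\rho(y)\subseteq\Omega$. Then $\partial E\cap\Omega$ is a one-dimensional $C^{1,\alpha/2}$ manifold, possibly empty. If such sets, with the same $\Lambda$ and $\alpha$, converge in $L^1_\loc$, then their boundaries converge locally in $C^1$.
\end{theorem}

For a partition $E=(E^1,\dots,E^N)$ of a disc $B$, let $\cP(E;B):=\sum_i\sigma^iP(E^i;B)$. We will use the usual compactness property. If the partitions $E_h$ minimize $\cP(\cdot\,;B)$ under compactly supported changes, up to errors tending to zero, then a subsequence converges in $L^1_\loc$ to a minimizing partition, and the measures $\cP(E_h;\cdot)$ converge weakly. The proof for sets, by gluing along a suitable circle \cite[Theorem 21.14]{Ma}, applies to partitions as well.

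\subsection{Transmission problems}
We write $C^{n,+}$ for $C^{n,\kappa}$ with some unspecified $\kappa>0$. Given a curve $\Gamma$ through a point, $\cC^{n,+}$ is the class of functions that are $C^{n,+}$ up to $\Gamma$ on either side, in some neighborhood of that point. The case $\Gamma=\emptyset$ is allowed.

\begin{theorem}[Piecewise Schauder theory \cite{LN,Zh}]\label{thm:Sch}
Let $n\ge0$, $\Gamma\in C^{n+1,+}$, and $\mathbb A,G\in\cC^{n,+}$, where $\mathbb A$ is uniformly positive definite. Every vector-valued $W^{1,2}$ solution of $\dv(\mathbb ADY+G)=0$ belongs to $\cC^{n+1,+}$.
\end{theorem}

\section{The Canham-Helfrich functional for branched multiphase membranes}\label{sec:form}

A {\it membrane} is a branched immersion $f\colon\Sigma\to\RR^3$ together with a partition $E=(E^1,\dots,E^N)$ of $\Sigma$ into sets of locally finite perimeter in $\Sigma\setminus\cB$. The length of the boundary of a phase is
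\begin{equation}\label{L}
L(f,E^i):=\int_{\partial^*E^i}|Df\,\tau|\,d\Haus^1
=\sup\Big\{\int_{E^i}\sum_{l=1}^3d\varphi^l\wedge df^l:\ \varphi\in \mathrm{Lip}_c(\Sigma\setminus\cB;\RR^3),\ |\varphi|\le1\Big\}.
\end{equation}
Here $Df\in W^{1,2}$ is evaluated at its Lebesgue points, which is possible $\Haus^1$-a.e. The identity follows by mollifying $f$ and applying Stokes' theorem. In a conformal chart, $|Df\,\tau|=e^\lambda$. The bending density of phase $i$ is
\begin{equation}\label{W}
W^i=k^iH^2+\mu^i(\kappa_1-\kappa_2)^2-\beta^iH_0^iH+\tfrac12\beta^i(H_0^i)^2 .
\end{equation}
The energy \eqref{CH} and the constrained quantities become
\[
\F(f,E):=\sum_i\Big(\int_{E^i}W^i\,dS_f+\sigma^iL(f,E^i)\Big),\quad
\G(f,E):=\Big(\frac13\int_\Sigma f\cdot\mathbf n\,dS_f,\ S_f(E^1),\dots,S_f(E^N)\Big).
\]
Fix $g\in\mathbb N_0$, areas $m^i>0$ with sum $m$, and a volume $e$ with $0<6\sqrt\pi\,e\le m^{3/2}$. A membrane is {\it admissible} if the genera of the components of $\Sigma$ add up to at most $g$ and $\G(f,E)=(e,m^1,\dots,m^N)$. A {\it minimizer} minimizes $\F$ among admissible membranes.

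\begin{theorem}[Existence]\label{thm:ex}
Assume \eqref{range}. Then a minimizer exists.
\end{theorem}

\begin{proof}
A suitable spheroid cut into zones is admissible. Let $(f_h,E_h)$ be a minimizing sequence. Since $W^i\ge\frac12k_-H^2-C$, both $\int H^2$ and the lengths are bounded. By \eqref{GB} the number of components is bounded too. We apply Theorem \ref{thm:CL} to each component, discard those whose area vanishes, and transport the partitions by $\phi_h$. The bounds on the metrics give local perimeter bounds in $\Sigma\setminus Z$. So the partitions subconverge in $L^1_\loc$ to a partition $E$.

The supremum in \eqref{L} is lower semicontinuous, because $Df_h\to Df$ in $L^2_\loc$. The finite set $Z$ is negligible for the perimeter. In a chart, the integrand $(W^i+C)\,dS_f$ is nonnegative and convex in $D^2f$. Its coefficients depend continuously on $Df$ and on the phase, which converge in measure. Hence its integral is lower semicontinuous by Ioffe's theorem \cite[Theorem 5.8]{AFP}. No area is lost and the images are bounded, so the phase areas and the volume converge. Thus $(f,E)$ is admissible and $\F(f,E)\le\liminf\F(f_h,E_h)$.
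\end{proof}

A point $x\in\Sigma\setminus\cB$ is called {\it classical} if $f$ maps a neighborhood of $x$ diffeomorphically onto a $C^1$ graph, and one of the following holds there.
\begin{itemize}
\item[(a)] There is one phase, and the graph is $C^\infty$.
\item[(b)] There are two phases, separated by a $C^\infty$ curve through $x$. The graph is $C^\infty$ up to this curve from either side.
\item[(c)] There are three phases $i,j,l$, separated by three arcs that issue from $x$ and are $C^1$ up to $x$. All other points are of type (a) or (b). The unit tangents of the arcs at $f(x)$ satisfy Young's law
\[
(\sigma^i+\sigma^j)\,t_{ij}+(\sigma^j+\sigma^l)\,t_{jl}+(\sigma^l+\sigma^i)\,t_{li}=0 .
\]
\end{itemize}
Classical points form an open set. Let $\cS$ be its complement in $\Sigma\setminus\cB$.

\begin{theorem}[Regularity]\label{thm:main}
Assume \eqref{range} and let $(f,E)$ be a minimizer. Then $f\in C^{1,\alpha}_\loc(\Sigma\setminus\cB)$ for some $\alpha>0$, and the Hausdorff dimension of $\cS$ is less than one. If \eqref{C} holds, then $\cS=\emptyset$.
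\end{theorem}

\begin{remark}\label{rem:C}\rm
In case (i) of the Introduction, $b\le\frac16\min\beta^i$ and $d\ge\frac12\min\beta^i-b\ge2b$, which gives \eqref{C}. In case (ii), let $\rho=\max\beta^i/\min\beta^i$. Then $a+b=(\rho-1)d$ and $b=\frac\theta2(a+b)$. The left-hand side of \eqref{C} is at most $\frac49(\rho-1)^2d^2$, and the right-hand side is $\rho d^2$. So $\rho<4$ suffices.
\end{remark}

\section{Linear estimates for composite plates}\label{sec:lin}

Given positive functions $k$ and $\mu$, define a symmetric operator $\cA$ on symmetric matrices by
\begin{equation}\label{A}
\cA M:M=k\,(M_{11}+M_{22})^2+\mu\,\big((M_{11}-M_{22})^2+4M_{12}^2\big).
\end{equation}

\begin{prop}[Decay for arbitrary phase patterns]\label{prop:plate}
Let $k_-,\mu_->0$ and assume \eqref{C}. There are $s\in(1,2)$ and $C$ with the following property. For all measurable $k\colon B_1\to[k_-,k_+]$ and $\mu\colon B_1\to[\mu_-,\mu_+]$, every $W^{2,2}$ solution of $\dv\dv(\cA D^2v)=0$ in $B_1$ satisfies
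\[
\int_{B_r}|D^2v|^2\le Cr^s\int_{B_1}|D^2v|^2\qquad\text{for all } r\in(0,1).
\]
\end{prop}

\begin{proof}
Put $c:=a+b+2d$. Condition \eqref{C} is equivalent to
\begin{equation}\label{C2}
\max\big\{a^2+\tfrac{82}9ab+b^2,\ a^2+6ab+5b^2\big\}<c^2 .
\end{equation}
Let $k_0$ and $\mu_0$ be the midpoints of the two intervals. Then $k_0+\mu_0=c/2$, $|k-k_0|\le a/2$, and $|\mu-\mu_0|\le b/2$. Keeping $c$ fixed, we may increase $a$ and $b$ slightly, so that both are positive.

{\it Step 1: A weighted duality.} Write $z=e^{t+i\theta}$. For $s\in[1,2)$ let $X_\pm$ be the space of real functions $|z|^{1\mp s/2}V(t,\theta)$ with $V\in W^{2,2}(\RR\times S^1)$, and set
\[
\|v\|_\pm^2:=\int_{\RR^2}|z|^{\pm s}\big(a|v_{z\bar z}|^2+b|v_{zz}|^2\big).
\]
We claim that for some $s>1$ and $\kappa<c$, every nonzero $v\in X_-$ has a nonzero partner $\varphi\in X_+$ with
\begin{equation}\label{infsup}
\int v_{z\bar z}\varphi_{z\bar z}\ge\kappa^{-1}\|v\|_-\|\varphi\|_+ .
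\end{equation}

Let $v=|z|^{1+s/2}V$ and $\varphi=|z|^{1-s/2}\Phi$, and expand $V$ and $\Phi$ in the modes $e^{i\xi t+in\theta}$. For $v$ such a mode is $z^p\bar z^q$, where
\[
p=\tfrac12\big(1+\tfrac s2+i\xi+n\big),\qquad q=\tfrac12\big(1+\tfrac s2+i\xi-n\big).
\]
For $\varphi$ it is $z^{1-\bar q}\bar z^{1-\bar p}$. Put $\Pi=pq(p-1)(q-1)$ and $S=\frac12(|p(p-1)|^2+|q(q-1)|^2)$. For real functions $|v_{zz}|=|v_{\bar z\bar z}|$, so Plancherel's theorem gives
\[
\|v\|_-^2=\sum_n\int w_-|\hat V|^2d\xi,\quad
\|\varphi\|_+^2=\sum_n\int w_+|\hat\Phi|^2d\xi,\quad
\int v_{z\bar z}\varphi_{z\bar z}=\sum_n\int\Pi\,\hat V\,\overline{\hat\Phi}\,d\xi,
\]
with $w_-=a|pq|^2+bS$ and $w_+=a|(p-1)(q-1)|^2+bS$. The quantities $w_\pm$ and $|\Pi|$ are comparable to $(1+n^2+\xi^2)^2$. In particular, $\|\cdot\|_\pm$ are equivalent to the $W^{2,2}$ norms on the cylinder. The choice $\hat\Phi=\Pi\hat V/w_+$ defines a real $\varphi\in X_+$, and it gives \eqref{infsup} with
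\[
\kappa^2=\sup_{n,\xi}\frac{w_-w_+}{|\Pi|^2}=\sup_{n,\xi}\big(a^2+Y_1ab+Y_2b^2\big).
\]
Here, with $P=|p|/|q-1|$ and $Q=|q|/|p-1|$,
\[
Y_1=\tfrac12\big(P^2+P^{-2}+Q^2+Q^{-2}\big),\qquad Y_2=\tfrac14\big(P/Q+Q/P\big)^2 .
\]
For $s=1$ we have
\[
P^2=\frac{(2n+3)^2+4\xi^2}{(2n+1)^2+4\xi^2},\qquad Q^2=\frac{(2n-3)^2+4\xi^2}{(2n-1)^2+4\xi^2}.
\]
Replacing $n$ by $-n$ swaps $P$ and $Q$, so it suffices to consider $n\ge0$.
\begin{itemize}
\item If $n=0$, then $P=Q\in[1,3]$. So $Y_1\le82/9$ and $Y_2=1$.
\item If $n=1$, then $Q=1$ and $P\in[1,5/3]$. So $Y_1<3$ and $Y_2<2$.
\item If $n\ge2$, then $P\in[1,7/5]$ and $Q\in[1/3,1]$. So $Y_1<6$ and $Y_2\le(233/105)^2<5$.
\end{itemize}
By \eqref{C2}, $\kappa<c$ for $s=1$. The numbers $|p|,|q|,|p-1|,|q-1|$ are at least $1/4$ for $s=1$, and they change by at most $|s-1|/4$. Hence $\kappa<c$ also for some $s>1$, which we fix.

{\it Step 2: Localization.} Assume first that $k$ and $\mu$ are constant near $0$, so that $v$ is smooth there. Extend them by $k_0$ and $\mu_0$ outside $B_1$. Subtracting an affine function, we may suppose $\|v\|_{W^{2,2}(B_1)}\le C\|D^2v\|_{L^2(B_1)}$. Let $\zeta\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, and let $T$ be the first-order Taylor polynomial of $v$ at $0$. Then $\tilde v:=\zeta v-T$ belongs to $X_-$, since $0<s<2$.

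For $\varphi\in C_c^\infty(\RR^2\setminus\{0\})$, testing the equation with $\zeta\varphi$ leaves only terms supported in $B_1\setminus B_{1/2}$. Therefore
\[
\Big|\int\cA D^2\tilde v:D^2\varphi\Big|\le C\|D^2v\|_{L^2(B_1)}\|\varphi\|_+ .
\]
On the other hand, $\int\mathrm{Re}(\tilde v_{zz}\overline{\varphi_{zz}})=\int\tilde v_{z\bar z}\varphi_{z\bar z}$ by integration by parts. Hence
\[
\frac1{16}\int\cA D^2\tilde v:D^2\varphi=\int\big(k\,\tilde v_{z\bar z}\varphi_{z\bar z}+\mu\,\mathrm{Re}(\tilde v_{zz}\overline{\varphi_{zz}})\big)
\ge\frac c2\int\tilde v_{z\bar z}\varphi_{z\bar z}-\frac12\|\tilde v\|_-\|\varphi\|_+ .
\]
By density, both inequalities hold for all $\varphi\in X_+$. With \eqref{infsup} we obtain $(c/\kappa-1)\|\tilde v\|_-\le C\|D^2v\|_{L^2(B_1)}$, which implies the assertion.

In general, replace $(k,\mu)$ by $(k_0,\mu_0)$ on $B_\veps$, and let $v_\veps\in v+W_0^{2,2}(B_1)$ solve the new equation. Then $\|D^2(v_\veps-v)\|_{L^2}\le C\|D^2v\|_{L^2(B_\veps)}\to0$, and the estimate passes to the limit.
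\end{proof}

Flattening a $C^{1,+}$ interface does not preserve $W^{2,2}$. The next lemma avoids this loss of a derivative.

\begin{lemma}[Transmission for plates]\label{lem:trans}
Let $n\ge0$ and $\Gamma\in C^{n+1,+}$. Let $\cA\in\cC^{n,+}$ be any field of symmetric, uniformly positive definite operators on symmetric matrices, and let $G\in\cC^{n,+}$ be a matrix field. If $v\in W^{2,2}$ solves $\dv\dv(\cA D^2v+G)=0$, then $D^2v\in\cC^{n,+}$. Moreover, there is a scalar $\varpi\in\cC^{n,+}$ with $\dv(\cA D^2v+G+\varpi J)=0$.
\end{lemma}

\begin{proof}
The distribution $\dv(\cA D^2v+G)\in W^{-1,2}$ is divergence free. Locally it therefore equals $-\dv(\varpi J)$ for some $\varpi\in L^2$. Hence there is an $\RR^2$-valued $\psi\in W^{1,2}$ with
\begin{equation}\label{pot}
\cA D^2v+G+\varpi J=\cof D\psi .
\end{equation}
For matrices $P,Z$, put $R(P,Z):=\cA P^s-\cof Z^s$ and
\begin{align*}
\mathfrak q(P,Z)&:=\cA^{-1}R:R+\Lambda|P^a|^2+2P:\cof Z+\veps\det Z\\
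&\phantom{:}=\cA P^s:P^s+\cA^{-1}\cof Z^s:\cof Z^s+\Lambda|P^a|^2+2P^a:Z^a+\veps\det Z .
\end{align*}
Since $2\det Z\ge|Z^a|^2-|Z^s|^2$, this form is positive definite if $\veps$ is small and then $\Lambda$ is large.

Let $Y=(Dv,\psi)$. Then $R(DY)=-G^s$ by \eqref{pot}, and $(D^2v)^a=0$. The terms $P:\cof Z$ and $\det Z$ are null Lagrangians. So the bilinear form associated with $\mathfrak q$ satisfies
\[
\int\mathfrak q(DY,D\Phi)=-\int\cA^{-1}G^s:R(D\Phi)\qquad\text{for all }\Phi\in C_c^\infty .
\]
Theorem \ref{thm:Sch} gives $Y\in\cC^{n+1,+}$, and \eqref{pot} then gives $\varpi\in\cC^{n,+}$.
\end{proof}

\section{Regularity of the surface}\label{sec:surf}

From now on, $(f,E)$ is a minimizer and $x_0\in\Sigma\setminus\cB$. All competitors will differ from $(f,E)$ in compact subsets of $\Sigma\setminus\cB$. By \eqref{GB} they have the same $\int K$. We may thus lower all $\gamma^i$ by the same small number. This leaves $a,b,d$ unchanged, and we obtain
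\[
k_->0,\qquad\mu_->0,\qquad W^i\ge c\,|\II|^2-C\quad\text{with } c>0 .
\]

\subsection{The constraints}

\begin{lemma}[Penalization]\label{lem:pen}
There are a neighborhood $\Omega$ of $x_0$ and a constant $\Lambda$ such that one of the following holds.
\begin{itemize}
\item[\rm(I)] If $(f',E')$ differs from $(f,E)$ in a compact subset of $\Omega$ and $|\G(f',E')-\G(f,E)|\le1/\Lambda$, then
\begin{equation}\label{pen}
\F(f,E)\le\F(f',E')+\Lambda|\G(f',E')-\G(f,E)| .
\end{equation}
For some $\vartheta=(\vartheta^0,\dots,\vartheta^N)$, the functional $\F+\vartheta\cdot\G$ is stationary under the variations $(f+t\varphi,E)$ with $\varphi\in W^{2,2}\cap C^1_c(\Omega)$.
\item[\rm(II)] The map $f$ is smooth on $\Sigma\setminus\cB$. Inequality \eqref{pen} holds for those competitors in {\rm(I)} that have $f'=f$ and use in $\Omega$ only phases present in the component of $x_0$. For some $\vartheta$, the functional $\F+\vartheta\cdot\G$ is stationary when $E$ is moved by a smooth flow supported in $\Omega$ and $f$ is kept fixed.
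\end{itemize}
\end{lemma}

\begin{proof}
Consider the derivative of $\G(f+t\varphi,E)$ at $t=0$, for smooth $\varphi$ with compact support in $\Sigma\setminus(\cB\cup\{x_0\})$. Suppose that it is onto $\RR^{N+1}$. Choose $\varphi_0,\dots,\varphi_N$ that are mapped to a basis, and choose $\Omega$ disjoint from their supports. By the inverse function theorem, a small change of $\G$ can be undone by adding $\sum t_j\varphi_j$, with $|t|$ and the change in energy bounded by a multiple of it. This gives \eqref{pen} and the Lagrange multiplier, so (I) holds.

Otherwise there is $\vartheta\ne0$ such that, with $\theta:=\sum_i\vartheta^i\chi_{E^i}$ and in conformal charts,
\[
\int\theta\,Df:D\varphi+\vartheta^0\int\varphi\cdot(\partial_1f\times\partial_2f)=0 .
\]
Points have zero capacity, so this holds for all $\varphi\in W^{1,2}$ with compact support in $\Sigma\setminus\cB$. The choice $\varphi=e^{-2\lambda}Df\,X$ gives $\int\theta\dv X=0$ for all smooth $X$. Thus $\theta$ is constant on each component, and $\theta\Delta f=\vartheta^0\partial_1f\times\partial_2f$. If $\vartheta^0=0$, then $\theta\neq0$ on some component, because all $m^i$ are positive. There $f$ would be harmonic, hence constant, which is impossible. So $\vartheta^0\ne0$. Then $\theta$ vanishes nowhere, and $f$ is smooth by elliptic regularity.

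Now move $E$ by flows supported in the component of $x_0$, away from $\cB\cup\{x_0\}$. A covector $\vartheta$ annihilates all resulting first variations of the phase areas only if $\theta$ is constant on that component. Hence these variations realize every vector with zero sum that involves only the phases present there. The inverse function theorem gives (II).
\end{proof}

In case (II) we discard the phases that are absent from the component of $x_0$. Fix a conformal chart with $x_0=0$ and $\lambda(0)=0$, and set
\[
\Psi(x,r):=\int_{B_r(x)}|D^2f|^2 .
\]
All discs below lie in a sufficiently small neighborhood of $0$. Constants $C$ may depend on the minimizer and on $x_0$, but not on the disc.

\subsection{H\"older continuity of the tangent plane}

\begin{lemma}\label{lem:holder}
There is $\alpha\in(0,1/4]$, depending only on the moduli, such that $\Psi(x,r)\le Cr^{2\alpha}$. In particular $f\in C^{1,\alpha}$ near $0$. Moreover,
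\begin{gather}
\cP(E;B_r(x))\le C(\Psi(x,r)+r),\label{Pb}\\
\cP(E;B_r(x))\le\cP(E';B_r(x))+\omega(x,r),\qquad\omega(x,r):=C(\Psi(x,r)+r^{1+\alpha}),\label{am}
\end{gather}
for every partition $E'$ that differs from $E$ in a compact subset of $B_r(x)$.
\end{lemma}

\begin{proof}
The first claim is clear in case (II), so assume (I). We omit the center $x$, and $C_0$ denotes constants that depend only on the moduli. The number $\delta^2:=\Psi(2r)-\Psi(r)$ is small by absolute continuity. Choose $\rho\in(r,2r)$ such that $Df\in W^{1,2}(\partial B_\rho)$ and $\rho\int_{\partial B_\rho}|D^2f|^2\le2\delta^2$. On this circle, $Df$ is within $C_0\delta$ of a conformal matrix $M$ whose factor is close to $1$.

The trace map $H^{5/2}(B_1)\to H^2(\partial B_1)\times H^1(\partial B_1)$ has a bounded right inverse, and $H^{5/2}(B_1)\subset C^1(\overline B_1)$. By scaling, we find $f'$ on $B_\rho$ with the Cauchy data of $f$ and
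\[
\|Df'-M\|_{L^\infty(B_\rho)}+\|D^2f'\|_{L^2(B_\rho)}\le C_0\delta .
\]
Replace $f$ by $f'$ in $B_\rho$ and fill $B_\rho$ with one phase. The result is a weak immersion, the new interface has length at most $Cr$, and $\G$ changes by at most $Cr^2$. Since $|\Delta f|=e^{2\lambda}|H|$, inequality \eqref{pen} gives $\int_{B_r}|\Delta f|^2\le C_0\delta^2+Cr$.

Next apply $\int|D^2w|^2=\int|\Delta w|^2$ to $w=\zeta(f-\ell)$. Here $\zeta$ is a cutoff between $B_{r/2}$ and $B_r$, and $\ell$ is the affine map for which $f-\ell$ and its gradient have zero mean on the annulus. By Poincar\'e's inequality,
\[
\Psi(r/2)\le C_0\int_{B_r}|\Delta f|^2+C_0(\Psi(r)-\Psi(r/2))\le C_0(\Psi(2r)-\Psi(r/2))+Cr .
\]
Filling the hole and iterating gives $\Psi(r)\le Cr^{2\alpha}$. Morrey's lemma gives $f\in C^{1,\alpha}$.

In both cases (I) and (II), comparison with $(f,E')$ yields
\[
\int_{B_r}e^\lambda\,d\cP(E;\cdot)\le\int_{B_r}e^\lambda\,d\cP(E';\cdot)+C(\Psi(r)+r^2).
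\]
Filling $B_\rho$ with one phase and letting $\rho\uparrow r$ proves \eqref{Pb}. For \eqref{am} we may assume $\cP(E';B_r)\le\cP(E;B_r)$. The claim then follows from \eqref{Pb}, because $e^\lambda$ oscillates by at most $Cr^\alpha$.
\end{proof}

\subsection{Comparison with a composite plate}
Assume (I). Rotate $\RR^3$ so that $Df(0)$ is the standard inclusion, and write $f=(\Theta,u)$ with $u=f^3$. On a small disc $B_R$ we have $|Df-Df(0)|\le C\eta$, where $\eta:=R^\alpha$. Define $\cA$ by \eqref{A}, with $(k,\mu)=(k^i,\mu^i)$ on $E^i$. Let $\nu$ be the measure $(1+|D^2f|^2)\,dx+\cP(E;\cdot)$ restricted to $B_R$. By Lemma \ref{lem:holder},
\begin{equation}\label{nu}
\nu(B_r(x))\le Cr^{2\alpha}\ \text{ for all discs},\qquad\nu(B_r(x))\le C(\Psi(x,r)+r)\ \text{ if }B_r(x)\subseteq B_R .
\end{equation}

The bending integrand is a polynomial of degree two in $D^2f$, with coefficients smooth in $Df$. At $Df(0)$ its quadratic part is $\cA D^2u:D^2u$. Stationarity under $f+t\varphi e_3$ therefore gives
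\begin{equation}\label{EL}
\Big|\int\cA D^2u:D^2\varphi\Big|\le C\int(\eta|D^2f|+1)|D^2\varphi|+C\int|D\varphi|\,d\nu\qquad\text{for all }\varphi\in C_c^\infty(B_R).
\end{equation}
Here the volume term has been estimated by $\int|\varphi|\le C\int|D\varphi|$. Since $\Delta f$ is normal to the surface, we also have
\begin{equation}\label{tan}
|\Delta\Theta|\le C\eta|D^2f| .
\end{equation}

\begin{lemma}[Comparison]\label{lem:comp}
For $B_r(x)\subseteq B_R$ there is $v\in W^{2,2}(B_r(x);\RR^3)$ such that $v^1$ and $v^2$ are harmonic, $\dv\dv(\cA D^2v^3)=0$, and
\[
\int_{B_r(x)}|D^2(f-v)|^2\le C\big(\eta^2\Psi(x,r)+r^{1+2\alpha}\big).
\]
\end{lemma}

\begin{proof}
Let $(v^1,v^2)$ have the boundary values of $\Theta$. The estimate for these components follows from \eqref{tan} and the $W^{2,2}$ estimate for the Dirichlet problem on a disc.

The Green function of $B=B_r(x)$ is at most $\frac1{2\pi}\log(2r/|y-z|)$. By \eqref{nu}, the Green potential of $\nu|_B$ is bounded by $Cr^{2\alpha}$. Its Dirichlet energy is thus at most $Cr^{2\alpha}\nu(B)$. Testing its equation with $|D\varphi|$, for $\varphi\in C_c^\infty(B)$, we get
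\[
\int|D\varphi|\,d\nu\le Cr^\alpha(\Psi(x,r)+r)^{1/2}\|D^2\varphi\|_{L^2}.
\]
As $r^\alpha\le\eta$, the right-hand side of \eqref{EL} is at most $C(\eta\Psi(x,r)^{1/2}+r^{1/2+\alpha})\|D^2\varphi\|_{L^2}$. Take the solution $v^3\in u+W_0^{2,2}(B)$ and let $\varphi\to u-v^3$.
\end{proof}

Call $x\in\Sigma\setminus\cB$ {\it subcritical} if $\Psi(x,r)\le Cr^{1+\delta}$ for some $C,\delta>0$ and all small $r$. This does not depend on the conformal chart.

\begin{prop}[Decay of curvature]\label{prop:sub}
The points of $\Sigma\setminus\cB$ that are not subcritical form a set of Hausdorff dimension less than one. If \eqref{C} holds, this set is empty.
\end{prop}

\begin{proof}
In case (II) there is nothing to prove. Assume (I) and \eqref{C}. Lemma \ref{lem:comp}, Proposition \ref{prop:plate}, and the estimates for harmonic functions give
\[
\Psi(0,tr)\le C(t^s+\eta^2)\Psi(0,r)+Cr^{1+2\alpha}\qquad\text{for }0<t<1,\ r\le R .
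\]
For small $R$, the iteration lemma \cite[Lemma III.2.1]{Gi} shows that $0$ is subcritical. The point $x_0$ was arbitrary.

Without \eqref{C}, consider $I(x):=1+\int|x-y|^{-1}d\nu(y)$. Let $M\nu$ be the maximal function. Splitting the integral at radius $\rho$ and using \eqref{nu} gives $I\le1+C(\rho M\nu+\rho^{2\alpha-1})$. Hence $I\le1+C(M\nu)^{(1-2\alpha)/(2-2\alpha)}$. By the weak $L^1$ bound for $M\nu$, we have $I\in L^{q_0}_\loc$ for some $q_0>2$ that depends only on $\alpha$. Also $\int|D\varphi|\,d\nu\le C\int I|D^2\varphi|$ by Fubini's theorem. So the right-hand side of \eqref{EL} is at most $C\int(\eta|D^2f|+I)|D^2\varphi|$, and this bound extends to $\varphi\in W^{2,2}_0(B_R)$.

Let $B_{2r}(x)\subseteq B_R$. Take a cutoff $\zeta$ between $B_r(x)$ and $B_{2r}(x)$, and the affine map $\ell$ for which $f-\ell$ and its gradient have zero mean on $B_{2r}(x)$. Test with $\zeta^2(u-\ell^3)$, and apply \eqref{tan} to $\zeta(\Theta-(\ell^1,\ell^2))$. Young's inequality and the Sobolev-Poincar\'e inequality give, for every $\veps>0$,
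\[
\Psi(x,r)\le(C\eta+\veps)\Psi(x,2r)+\frac{C_\veps}{r^2}\Big(\int_{B_{2r}(x)}|D^2f|\Big)^2+C'_\veps\int_{B_{2r}(x)}I^2 .
\]
Here $C_\veps$ depends only on $\veps$ and the moduli. For small $\veps$ and $R$, Gehring's lemma \cite[Proposition V.1.1]{Gi} yields $D^2f\in L^q$ near $0$, with $q\in(2,4)$ depending only on the moduli.

Fix $\varsigma\in(2-q/2,1)$. For $\Haus^\varsigma$-a.e.\ $x$ we have $\int_{B_r(x)}|D^2f|^q\le r^\varsigma$ for all small $r$. At such points H\"older's inequality gives $\Psi(x,r)\le Cr^{2-(4-2\varsigma)/q}$, and this exponent exceeds $1$.
\end{proof}

\section{Regularity of the interfaces}\label{sec:int}

\subsection{Two dominant phases}
If only one phase is available, $f$ and $E$ satisfy the conclusions below with $O=\emptyset$. Otherwise, fix two phases $i\ne j$, let $O$ be the union of all others, and put
\[
\exc(x,r):=r^{-1}\Psi(x,r)+r^{-2}|O\cap B_r(x)| .
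\]

\begin{lemma}[$\veps$-regularity]\label{lem:eps}
There are $\veps,R>0$ such that the following holds if $B_r(x)\subseteq B_R$ and $\exc(x,r)\le\veps$. We have $|O\cap B_{r/2}(x)|=0$ and
\begin{equation}\label{mor}
\Psi(y,\rho)\le Cr^{-\alpha}\rho^{1+\alpha}\qquad\text{for all }y\in B_{r/2}(x),\ \rho\le r/2 .
\end{equation}
Moreover, $E^i$ satisfies the hypothesis of Theorem \ref{thm:Ta} in $B_{r/2}(x)$, with $\Lambda=Cr^{-\alpha}$.
\end{lemma}

\begin{proof}
{\it Step 1: The other phases.} We show that, if $\exc(x,r)$ is small,
\begin{equation}\label{O}
|O\cap B_{r/2}(x)|\le C\omega(x,r)^2 .
\end{equation}
Omit the center and let $V(\rho):=|O\cap B_\rho|$. Assign $O\cap B_\rho$ either to phase $j$ or to phase $i$. The weighted perimeter in $B_\rho$ becomes $(\sigma^i+\sigma^j)P(E^i;B_\rho)$ or $(\sigma^i+\sigma^j)P(E^j;B_\rho)$, respectively. The smaller of these is at most $\sigma^iP(E^i;B_\rho)+\sigma^jP(E^j;B_\rho)$. For a.e.\ $\rho<r$, the additional cost on $\partial B_\rho$ is at most $CV'(\rho)$.

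Thus \eqref{am} gives $P(O;B_\rho)\le C(\omega(x,r)+V'(\rho))$. By the isoperimetric inequality, $V^{1/2}\le C_1(\omega(x,r)+V')$. If $V(r/2)^{1/2}>2C_1\omega(x,r)$, then $(V^{1/2})'\ge1/(4C_1)$ on $(r/2,r)$. This forces $V(r)\ge r^2/(8C_1)^2$, contrary to the smallness assumption.

{\it Step 2: Decay.} We claim that there are $\veps_0,t_0,R>0$ such that, if $B_r(x)\subseteq B_R$ and $\exc(x,r)\le\veps_0$, then
\begin{equation}\label{dec}
\Psi(x,tr)\le t^{3/2}\big(\Psi(x,r)+r^{1+\alpha}\big)\qquad\text{for some }t\in[t_0,1/2].
\end{equation}
In case (II), $t=1/2$ works. In case (I), suppose that the claim fails. Then there are discs $B_{r_h}(x_h)$ shrinking to $0$ such that $\exc(x_h,r_h)\to0$ and \eqref{dec} fails for all $t\in[1/h,1/2]$. Rescale these discs to $B_1$. By \eqref{am}, the partitions subconverge to a minimizing partition, which has only the phases $i$ and $j$. Its interface is a locally finite union of disjoint segments. So near $0$ it is empty or straight.

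Let $S_h:=\Psi(x_h,r_h)+r_h^{1+\alpha}$, and take $v_h$ from Lemma \ref{lem:comp}. Since $\eta\to0$, we have $\int|D^2(f-v_h)|^2=o(S_h)$. After subtracting affine maps, the functions $\tilde v_h(y):=v_h(x_h+r_hy)/(r_hS_h^{1/2})$ subconverge weakly in $W^{2,2}(B_1)$ to some $v$. The rescaled coefficients converge a.e., so $v$ solves the limit equations. Testing with a cutoff times $\tilde v_h-v$ shows that the convergence is strong in $W^{2,2}_\loc$. By Lemma \ref{lem:trans}, $D^2v$ is bounded near $0$. Hence, for a small fixed $t$,
\[
\lim_{h\to\infty}S_h^{-1}\Psi(x_h,tr_h)=\int_{B_t}|D^2v|^2<t^{3/2},
\]
which is a contradiction.

{\it Step 3: Iteration.} Take $\veps_1\le\veps_0$ small and decrease $R$ so that $R^\alpha\le\veps_1/4$. Suppose $\exc(y,\rho)\le\veps_1$, and take $t$ from \eqref{dec}. With \eqref{O} we find
\[
\exc(y,t\rho)\le\tfrac54\,2^{-1/2}\veps_1+Ct_0^{-2}\veps_1^2\le\veps_1 .
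\]
Let $\veps:=\veps_1/4$. For each $y\in B_{r/2}(x)$ we can start from $\rho_0=r/2$. We obtain radii with $\rho_{n+1}/\rho_n\in[t_0,1/2]$ and $\exc(y,\rho_n)\le\veps_1$. So no such $y$ is a density point of $O$.

By \eqref{dec} and $\alpha\le1/4$, the numbers $z_n:=\rho_n^{-1-\alpha}\Psi(y,\rho_n)$ satisfy $z_{n+1}\le2^{-1/4}(z_n+1)$. Hence $z_n\le z_0+C\le Cr^{-\alpha}$, which gives \eqref{mor}. The last assertion follows from \eqref{am} and \eqref{mor}.
\end{proof}

\subsection{Smoothness}

\begin{prop}\label{prop:smooth}
In the situation of Lemma \ref{lem:eps}, every point of $B_{r/2}(x)$ is classical, of type {\rm(a)} or {\rm(b)}.
\end{prop}

\begin{proof}
Recenter at the point in question and use the coordinates $y=\Theta(x)$. The map $\Theta$ is a $C^{1,\alpha}\cap W^{2,2}$ diffeomorphism near $0$. So the surface is the graph of a function $U\in C^{1,\alpha}\cap W^{2,2}$, and \eqref{mor} gives
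\begin{equation}\label{morU}
\int_{B_\rho(y)}|D^2U|^2\le C\rho^{1+\alpha}
\end{equation}
for all small discs. After a rotation, the interface is $\Gamma=\{y_2=w(y_1)\}$ with $w\in C^{1,+}$. If there is no interface, all terms involving $\Gamma$ below are absent. Let $p:=DU$. Up to a constant, the local form of $\F+\vartheta\cdot\G$ is
\[
\int\big(\cW(p,Dp)+\vartheta^0U\big)\,dy+\int_\Gamma\ell(p,\tau)\,d\Haus^1,\qquad
\ell(p,\tau)=(\sigma^i+\sigma^j)\sqrt{|\tau|^2+(p\cdot\tau)^2}.
\]
On each phase, $\cW(p,M)$ is smooth in $p$. It is a polynomial of degree two in $M^s$ whose quadratic part is positive definite. Note that $\partial^2_{\tau_2}\ell>0$ at $\tau=(1,w')$.

In case (II), $U$ is smooth. Then $w$ is a $C^1$ critical point of a one-dimensional integral whose integrand is smooth and has positive second derivative in $w'$. So $w$ is smooth.

Assume (I). We prove by induction that
\[
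w\in C^{n+1,+}\quad\text{and}\quad p\in\cC^{n,+}\qquad\text{for all }n\ge0 .
\]
This holds for $n=0$. Suppose that it holds for some $n$.

{\it Step 1: The surface.} Put $F:=\cW_p-\frac12\vartheta^0y$. We construct $G\in\cC^{n,+}$ such that
\begin{equation}\label{G}
\int G:Dq=\int F\cdot q+\int_\Gamma\ell_p\cdot q\,d\Haus^1
\end{equation}
for all vector fields $q$ supported near $0$. The last integral has the form $\int B(y_1)\cdot q(y_1,w(y_1))\,dy_1$ with $B\in C^{n,+}$. Any term of this form is represented by the field $-\chi_{\{y_2>w\}}B(y_1)\otimes e_2\in\cC^{n,+}$.

For $n=0$, the term with $F$ is represented by the gradient of a Newtonian potential of $F$. This gradient is H\"older continuous by \eqref{morU}, since $|F|\le C(1+|D^2U|^2)$. For $n\ge1$ we have $F\in\cC^{n-1,+}$. Extend $F$ from either side to $F^\pm\in C^{n-1,+}$ and solve $-\Delta\xi^\pm=F^\pm$. The field that equals $D\xi^\pm$ on the two sides lies in $\cC^{n,+}$. It represents $F$ up to a term on $\Gamma$ of the form just treated. This proves \eqref{G}.

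Stationarity under $U+t\varphi$ now reads $\dv\dv(\cW_M+G)=0$. The field $\cW_M$ is affine in $D^2U$, with coefficients in $\cC^{n,+}$. Lemma \ref{lem:trans} gives $p\in\cC^{n+1,+}$, and a function $\varpi\in\cC^{n,+}$ such that
\begin{equation}\label{pi}
\int(\cW_M+G):Dq=-\int\varpi J:Dq .
\end{equation}
By approximation, \eqref{G} and \eqref{pi} hold for all Lipschitz $q$ with small support.

{\it Step 2: The interface.} Let $X$ be a smooth vector field supported near $0$, and let $\Phi_t:=\mathrm{id}+tX$. The variation $f+t(X\circ\Theta,0)$ replaces $U$ by $U\circ\Phi_t^{-1}$ and $\Gamma$ by $\Phi_t(\Gamma)$. With the Lipschitz field $q:=-DX^Tp$, stationarity gives
\begin{align*}
0={}&\int\Big((\cW+\vartheta^0U)\dv X-\cW_M:(Dp\,DX)\Big)+\int_\Gamma\ell_\tau\cdot DX\tau\,d\Haus^1\\
&+\int\big(\cW_M:Dq+\cW_p\cdot q\big)+\int_\Gamma\ell_p\cdot q\,d\Haus^1 .
\end{align*}
By \eqref{G} and \eqref{pi}, the second line equals $\int(-\varpi J:Dq+\frac12\vartheta^0y\cdot q)$. The second derivatives of $X$ cancel in
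\[
J:Dq=\partial_1q_2-\partial_2q_1=\sum_l(\partial_1X_l\,\partial_2p_l-\partial_2X_l\,\partial_1p_l).
\]
Hence there is a matrix field $T\in\cC^{n,+}$ with
\[
\int T:DX+\int_\Gamma\ell_\tau\cdot DX\tau\,d\Haus^1=0 .
\]
This identity extends to $X\in C^1_c$. Insert $X=\zeta(y_1)\,\zeta_0((y_2-w(y_1))/\veps)\,e_2$, where $\zeta_0$ is a cutoff equal to $1$ near $0$, and let $\veps\to0$. Denoting the upper and lower traces of $T$ by $T^\pm$, we obtain in the sense of distributions
\[
-\frac d{dy_1}\,\ell_{\tau_2}\big(p(y_1,w),(1,w')\big)=e_2\cdot(T^+-T^-)(-w',1).
\]
The right-hand side is in $C^{n,+}$, and $y_1\mapsto p(y_1,w(y_1))$ is in $C^{n+1,+}$. Since $\partial_{\tau_2}^2\ell>0$, the implicit function theorem gives $w'\in C^{n+1,+}$. This completes the induction.

The neighborhood may shrink with $n$. But the argument applies at every point of $B_{r/2}(x)$, so the proposition follows.
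\end{proof}

\subsection{Junctions}

\begin{lemma}[Minimizing cones]\label{lem:cone}
A conical partition of $\RR^2$ that minimizes $\cP$ consists of one phase, of two half-planes, or of three sectors of distinct phases that satisfy Young's law.
\end{lemma}

\begin{proof}
Suppose there is more than one phase. The interface consists of $n\ge2$ rays with unit directions $t_j$, listed in cyclic order. Let $s_j$ be the coefficient $\sigma^i$ of the sector between $t_j$ and $t_{j+1}$, and put $w_j:=(s_{j-1}+s_j)t_j$. Moving the vertex shows that $\sum w_j=0$. This settles the cases $n=2,3$.

Let $n\ge4$. All angles are less than $\pi$, because $\sum w_j=0$. Move the common endpoint of the segments $[0,t_j]$ and $[0,t_{j+1}]$ a distance $\veps$ in the direction of $w_j+w_{j+1}$, and join it to $0$. This gains $\veps|w_j+w_{j+1}|+O(\veps^2)$ and costs at most $\veps(s_{j-1}+s_{j+1})$. So $|w_j+w_{j+1}|\le s_{j-1}+s_{j+1}$, and therefore
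\[
|w_1+w_2|+|w_2+w_3|\le s_0+s_1+s_2+s_3=|w_1|+|w_3| .
\]
But the $w_j$ are the consecutive sides of a strictly convex polygon. Thus $0$, $w_1$, $w_1+w_2$, and $w_1+w_2+w_3$ are the vertices of a convex quadrilateral. The sum of its diagonals strictly exceeds the sum of two opposite sides, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:class}
Every subcritical point is classical.
\end{prop}

\begin{proof}
Let $0$ be subcritical, so that $\omega(0,r)\le Cr^{1+\delta}$ for some $\delta>0$. Write $\cP(r):=\cP(E;B_r)$ and $Z(r):=\sum_i\sigma^i\Haus^0(\partial^*E^i\cap\partial B_r)$. Comparison with the cone over the trace of $E$ on $\partial B_r$ gives
\begin{equation}\label{cone}
\cP(r)\le rZ(r)+Cr^{1+\delta}\qquad\text{for a.e.\ small }r .
\end{equation}
By the coarea formula, $\cP'\ge Z$. So $\cP(r)/r+Cr^\delta$ is nondecreasing for a suitable $C$, and $\cP(r)/r$ has a finite limit $\theta_0$ as $r\to0$.

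Every sequence of blow-ups at $0$ subconverges to a minimizing partition of $\RR^2$ with $\cP(r)=\theta_0r$. For the limit, cone comparison gives $Z\ge\theta_0$. Thus equality holds in the coarea inequality $\int_0^rZ\le\cP(r)$. The reduced boundaries are then radial, so the limit is one of the cones in Lemma \ref{lem:cone}. If some blow-up limit has at most two phases, then Lemma \ref{lem:eps} applies at $0$, and Proposition \ref{prop:smooth} concludes the proof.

Otherwise all blow-up limits are triple junctions. Take a convergent sequence of blow-ups, with radii $r_h\to0$. Cover $\overline B_2\setminus B_{1/2}$ by finitely many discs $B_{\rho/2}(y)$ such that $B_\rho(y)\subset B_3$ meets at most two phases of the limit. Then $\exc(r_hy,r_h\rho)\to0$ for a suitable pair of phases, because $\Psi(0,3r_h)=o(r_h)$. By Lemma \ref{lem:eps} and Theorem \ref{thm:Ta}, the rescaled interfaces converge in $C^1$ on the annulus. By Proposition \ref{prop:smooth}, its points are of type (a) or (b).

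The sequence was arbitrary. So in a punctured disc all points are of type (a) or (b), and the interface consists of three arcs that cross each circle once and transversally. Parametrize them as $c_j(r)$, $j=1,2,3$, with $|c_j(r)|=r$.

Now $Z(r)$ is the sum of the line tensions of the three arcs, and each arc has length at least $r$ in $B_r$. By \eqref{cone}, each has length at most $r+Cr^{1+\delta}$ there. It follows that
\[
|c_j(r)-c_j(\rho)|\le r-\rho+Cr^{1+\delta}\qquad\text{for }r/2\le\rho\le r .
\]
Hence the angle between $c_j(r)$ and $c_j(\rho)$ is at most $Cr^{\delta/2}$. Summing over dyadic scales shows that $c_j(r)/r$ converges, so the blow-up limit is unique. The $C^1$ convergence on annuli shows that $c_j'(r)$ converges to the same vector. The arcs are therefore $C^1$ up to $0$. Young's law holds for the limit cone, and $Df(0)$ is an isometry. Thus $0$ is of type (c).
\end{proof}

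\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:holder} gives $f\in C^{1,\alpha}_\loc(\Sigma\setminus\cB)$. By Proposition \ref{prop:class}, no point of $\cS$ is subcritical. Proposition \ref{prop:sub} gives both assertions on $\cS$.
\end{proof}

\subsection{Embedded minimizers}
We return to the original values of the $\gamma^i$ and put
\[
\Lambda_0:=\Big(\sum_im^i(\beta^iH_0^i)^2\Big)^{1/2},\qquad \F_*:=32\pi k_--\sqrt{32\pi}\,\Lambda_0 .
\]

\begin{cor}[Solution of the strong formulation]\label{cor:emb}
Assume \eqref{range}, \eqref{C}, and $\F_*>0$. Suppose that some admissible membrane has energy less than $\F_*$. Then every minimizer is a $C^1$ embedding of a connected surface, and all its points are classical. Its interface is a finite network.

If $N=2$, the phases are smooth compact surfaces whose common boundary consists of finitely many disjoint smooth closed curves. They minimize \eqref{CH} among all closed, embedded, $C^1$, and piecewise smooth two-phase surfaces of genus at most $g$ with the given areas and volume.
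\end{cor}

\begin{proof}
Let $y^2:=\int H^2\,dS_f$. By \eqref{W}, $\F\ge k_-y^2-\Lambda_0y$. The right-hand side equals $\F_*>0$ at $y=\sqrt{32\pi}$ and increases from there on. So minimizers have $y^2<32\pi$. By \eqref{GB}, $\Sigma$ is connected, $\cB=\emptyset$, and $f$ is injective. Theorem \ref{thm:main} and the compactness of $\Sigma$ give the stated structure. Finally, the surfaces in the last sentence are admissible membranes.
\end{proof}

\begin{remark}\rm
For every reduced volume $6\sqrt\pi\,e/m^{3/2}\in(0,1]$ there is a smooth embedded sphere with $\int H^2<32\pi$ \cite{Sc}. Dividing it into phases verifies the energy hypothesis in two situations.
\begin{itemize}
\item The areas $m^i$ are arbitrary, the $\beta^i$ are close to each other, and $|\gamma^i|$, $|H_0^i|$, $\sigma^i$ are small.
\item Phase $1$ has $k^1=k_-$ and $\gamma^1=H_0^1=0$, and the other phases have small area. Here the line tensions and the remaining parameters are arbitrary, subject to \eqref{range} and \eqref{C}.
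\end{itemize}
For the problem among embedded spheres, the Gauss-Bonnet theorem allows one to subtract $\max_j\gamma^j$ from every $\gamma^i$ first. Only the differences $\gamma^i-\gamma^j$ matter in that case.
\end{remark}

\end{document}
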